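\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}

\newcommand\ex{\ensuremath{\mathrm{ex}}}
\newcommand\cH{{\mathcal H}}
\newcommand\eps{\varepsilon}
\newcommand\Prob{{\mathbb P}}

\title{On the Tur\'an number of expansions of sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Mubayi and Verstra\"ete asked whether the 3-expansion of every graph with an acyclic 3-coloring has Tur\'an number $O(n^2)$. We show that this Tur\'an number can be as large as $n^{5/2-\eps}$. More generally, for $r\ge 2$, $d\ge 1$ and $(r,d)\neq(2,1)$, we construct a properly $r$-colored graph in which any two color classes induce a $d$-degenerate graph, and whose $r$-expansion has Tur\'an number between $n^{r-1/(d+1)-\eps}$ and $O(n^{r-1/(d+1)})$. In particular, there are 2-degenerate bipartite graphs with Tur\'an number at least $n^{5/3-\eps}$, where the degeneracy conjecture of Erd\H os predicted $O(n^{3/2})$.
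\end{abstract}

\section{Introduction}

For an $r$-uniform hypergraph ($r$-graph) $\mathcal F$, the \textit{Tur\'an number} $\ex_r(n,\mathcal F)$ is the largest size of an $r$-graph on $n$ vertices with no copy of $\mathcal F$. We omit the index when $r=2$. To form the \textit{$r$-expansion} $F^r$ of a graph $F$, we enlarge every edge by $r-2$ new vertices that belong to no other hyperedge. In particular, $F^2=F$. The study of $\ex_r(n,F^r)$ goes back to Mubayi \cite{Mu} and is surveyed in \cite{MuVe}. Let $\ex(n,K_r,F)$ denote the largest number of $r$-cliques in an $F$-free graph on $n$ vertices \cite{AS}. These cliques form an $F^r$-free hypergraph, hence $\ex(n,K_r,F)\le \ex_r(n,F^r)$. Gerbner \cite{Ge} proved that the two sides differ by $O(n^{r-1})$.

One of the main problems on expansions is to decide which graphs satisfy $\ex_3(n,F^3)=O(n^2)$. Kostochka, Mubayi and Verstra\"ete \cite{KMV} showed that all graphs of treewidth at most two do. For some of them the exact value is known when $n$ is large: Cheng, Gerbner, Hama Karim and Zhou \cite{fan} found it for fans, and Cheng, Gerbner and Hama Karim \cite{book} for books. On the other hand, the growth is superquadratic if in every proper 3-coloring of $F$, any two color classes span a cycle \cite{KMV}.

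A proper coloring is \textit{acyclic} if any two color classes induce a forest. Graphs of treewidth at most two have acyclic 3-colorings, and Mubayi and Verstra\"ete \cite[Section 3.7]{MuVe} asked whether $\ex_3(n,F^3)=O(n^2)$ for every graph $F$ with an acyclic 3-coloring. The planar case of this question appears already in \cite{KMV}, next to the question whether expansions of even wheels have quadratic Tur\'an numbers. Goenka \cite{Go} recently answered the latter by proving $\ex(n,K_3,K_{1,2,2})\ge n^{2.0002}$ for large $n$. Even wheels have no acyclic 3-coloring, so this leaves the former question open.

There is a parallel problem for graphs. A graph is \textit{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors. Erd\H os \cite{Er} conjectured that $\ex(n,F)=O(n^{2-1/d})$ for every $d$-degenerate bipartite graph $F$. This is true if all degrees in one part are at most $d$ \cite{Fu,AKS}, and for $d$-degenerate blow-ups of trees \cite{GJN}. Alon, Krivelevich and Sudakov \cite{AKS} proved the general bound $O(n^{2-1/(4d)})$. In 2026, OpenAI \cite{OA} disproved the conjecture with a 2-degenerate graph whose Tur\'an number is at least $n^{3/2+\delta}$ for a small $\delta>0$.

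Let us call a proper coloring \textit{$d$-degenerate} if any two color classes induce a $d$-degenerate graph. The 1-degenerate colorings are exactly the acyclic ones. Thus both problems above ask whether a $d$-degenerate $r$-coloring of $F$ forces $\ex_r(n,F^r)=O(n^{r-1/d})$. For $(r,d)=(2,1)$ it does, since forests have linear Tur\'an numbers. We show that in every other case it does not, and that $1/d$ has to be lowered at least to $1/(d+1)$.

\begin{thm}\label{main}
Let $r\ge 2$ and $d\ge 1$ with $(r,d)\ne(2,1)$, and let $\eps>0$. There is a graph $F$ with a $d$-degenerate $r$-coloring such that for sufficiently large $n$,
\[
n^{r-\frac1{d+1}-\eps}\le \ex(n,K_r,F)\le \ex_r(n,F^r)=O\big(n^{r-\frac1{d+1}}\big).
\]
\end{thm}

The case $r=3$, $d=1$ answers the question of Mubayi and Verstra\"ete.

\begin{cor}\label{acyclic}
For every $\eps>0$ there is a graph $F$ with an acyclic $3$-coloring such that $\ex_3(n,F^3)\ge n^{5/2-\eps}$ for sufficiently large $n$.
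\end{cor}

The case $r=2$ gives the following. To our knowledge, no exponent close to $5/3$ was known for 2-degenerate graphs.

\begin{cor}\label{degenerate}
For every $d\ge 2$ and $\eps>0$ there is a $d$-degenerate bipartite graph $F$ such that $\ex(n,F)\ge n^{2-1/(d+1)-\eps}$ for sufficiently large $n$.
\end{cor}

The idea is easiest to see for $r=2$. One part of our graph consists of functions, the other part consists of partial functions, and a function is joined to its restrictions. If some partial functions pairwise have common neighbors, then they have a common extension. This extension need not be a vertex, but it restricts them just as a common neighbor would. In this way, vertices of degree two make copies of $K_{d,t}$ behave like copies of $K_{d+1,t}$. Gluing partial functions is familiar from direct product testing \cite{GS}. As in \cite{OA}, the vertices are a random sample from a product space of logarithmic dimension, but the adjacency rule and the analysis are different.

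\section{Preliminaries}

Fix $d\ge1$ and $\eps>0$. For an integer $M\ge 3$, let
\[
L=M^d,\qquad q=LM,\qquad \ell=\lceil\log_2 q\rceil,\qquad k=6d\ell,\qquad Q=\frac{q}{2k},\qquad t=2q.
\]
Since $k=O(\log M)$, we can fix $M$ so large that $4M\le Q^{1/(d+1)+\eps/2}$. All these numbers are constants from now on. Given a large $n$, let $m$ be the integer with $Q^{m-1}<n\le Q^m$. Using $2^q\ge 24M$ and $Q\le q/2$, we obtain
\begin{equation}\label{param}
(4M)^{-m}\ge \frac{n^{-\frac1{d+1}-\frac\eps2}}{4M},\qquad
3\cdot 2^{-qm}\le \frac{(4M)^{-m}}2,\qquad
2^{-\ell m}\le \frac{2^{-m}}{n}.
\end{equation}

Our ground set is $W=[m]\times[L]\times[M]$. It is the union of the $m$ \textit{layers} $W_i=\{i\}\times[L]\times[M]$, each of size $q$. Note that $W$ has only $2^{qm}$ subsets, which is polynomial in $n$. This makes the following union bound effective.

\begin{lemma}\label{sample}
Assign independent and identically distributed random subsets of $W$ to $n$ vertices. Consider at most $2^{qm}$ properties of $s$-tuples of subsets of $W$, and assume that each of them holds for the sets of $s$ given distinct vertices with probability at most $2^{-m}n^{-s}$. Then with probability at least $1-2^{-qm}$, none of the properties holds for $t$ pairwise disjoint $s$-tuples of distinct vertices.
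\end{lemma}

\begin{proof}[\bf Proof]
There are at most $2^{qm}n^{st}$ ways to choose a property and $t$ disjoint tuples. Disjoint tuples are independent, hence the probability of failure is at most $2^{qm}n^{st}(2^{-m}n^{-s})^t=2^{-qm}$.
\end{proof}

We define a random bipartite graph $G_0$ with parts $A$ and $B$ of size $n$. Every vertex $v$ receives a set $S(v)\subseteq W$, independently of the other vertices. Distinct vertices may receive the same set.
\begin{itemize}
\item For $a\in A$, the set $S(a)$ is the graph of a uniformly random function $[m]\times[L]\to[M]$. Thus $S(a)$ has $L$ elements in each layer.
\item For $b\in B$, the set $S(b)$ consists of one uniformly random element from each layer, chosen independently.
\end{itemize}
We join $a$ and $b$ if $S(b)\subseteq S(a)$. For every value of $S(a)$, this has probability $(L/q)^m=M^{-m}$.

We say that $G_0$ is \textit{spread} if the following holds. Whenever $X_1,\dots,X_t\subseteq A$ are pairwise disjoint $d$-sets, $Y_1,\dots,Y_t\subseteq B$ are $t$-sets, and $X_i$ is completely joined to $Y_i$ for every $i$, we have
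\begin{equation}\label{spread}
\Big|\bigcup_{b\in Y_1\cup\dots\cup Y_t}S(b)\Big|>\ell Lm.
\end{equation}

\begin{lemma}\label{key}
The graph $G_0$ is spread with probability at least $1-2\cdot 2^{-qm}$.
\end{lemma}

\begin{proof}[\bf Proof]
We start with the standard list recovery argument for random codes. Let $U\subseteq W$ with $|U|\le km$, and let $b\in B$. By the inequality of arithmetic and geometric means,
\[
\Prob(S(b)\subseteq U)=\prod_{i=1}^m\frac{|U\cap W_i|}{q}\le\Big(\frac kq\Big)^m=(2Q)^{-m}\le\frac{2^{-m}}{n}.
\]
Therefore, by Lemma \ref{sample} with $s=1$, the following holds with probability at least $1-2^{-qm}$.
\begin{itemize}
\item[(i)] For every $t$-set $Y\subseteq B$ we have $|\bigcup_{b\in Y}S(b)|>km$.
\end{itemize}

Next let $U\subseteq W$ with $|U|\le \ell Lm$, and let $a_1,\dots,a_d\in A$ be distinct. A fixed set of $km$ elements of $W$ lies in $S(a_1)\cap\dots\cap S(a_d)$ with probability either $0$ or $M^{-dkm}=L^{-km}$. Hence
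\[
\Prob\big(|U\cap S(a_1)\cap\dots\cap S(a_d)|\ge km\big)\le\binom{\ell Lm}{km}L^{-km}\le\Big(\frac{e\ell}{k}\Big)^{km}\le 2^{-km}.
\]
By \eqref{param} we have $2^{-km}\le 2^{-d\ell m}\le 2^{-m}n^{-d}$. Therefore, by Lemma \ref{sample} with $s=d$, the following holds with probability at least $1-2^{-qm}$.
\begin{itemize}
\item[(ii)] If $U\subseteq W$ and $|U|\le \ell Lm$, then there are no $t$ pairwise disjoint $d$-sets $X\subseteq A$ with $|U\cap\bigcap_{a\in X}S(a)|\ge km$.
\end{itemize}

Assume that (i) and (ii) hold. Take sets $X_i$ and $Y_i$ as in the definition, and let $U$ be the union in \eqref{spread}. For each $i$, the set $U\cap\bigcap_{a\in X_i}S(a)$ contains $\bigcup_{b\in Y_i}S(b)$, thus it has more than $km$ elements by (i). Now (ii) implies $|U|>\ell Lm$.
\end{proof}

For the upper bound we will choose vertices of an $n$-vertex hypergraph randomly, one after another. Assume that a random vertex $x$ and a tuple $R$ of random vertices have already been chosen. To \textit{resample $x$ given $R$} means to choose a further vertex $x'$ whose distribution, conditioned on all the earlier choices, is the distribution of $x$ conditioned on $R$ alone. Then $(x',R)$ has the same distribution as $(x,R)$.

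\begin{lemma}\label{resample}
Assume that $R$ is an $s$-tuple and $(x,R)$ takes each value with probability at most $\eta n^{-s}$. If $x'$ is obtained by resampling $x$ given $R$, and $z$ is any vertex chosen before $x'$, then $\Prob(x'=z)\le\eta$.
\end{lemma}

\begin{proof}[\bf Proof]
Summing over the at most $n^s$ possible values $\rho$ of $R$, we obtain
\[
\Prob(x'=z)\le\sum_\rho\Prob(R=\rho)\max_v\Prob(x=v\mid R=\rho)=\sum_\rho\max_v\Prob(x=v,\,R=\rho)\le\eta.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

We treat the cases $r\ge3$ and $r=2$ separately. In both cases $F$ contains $t$ disjoint copies of $K_{d,t}$, and the remaining vertices of $F$ force the union in \eqref{spread} to be small. The middle inequality of the theorem was explained in the introduction.

\begin{proof}[\bf Proof of Theorem \ref{main} for $r\ge 3$]
We build $F$ together with an $r$-coloring. We start with a clique on $v_1,\dots,v_r$, where $v_s$ has color $s$. Then for every ordered triple $(\alpha,\beta,\gamma)$ of distinct colors we add the following new vertices, in this order.
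\begin{enumerate}
\item Disjoint $d$-sets $X_1,\dots,X_t$ of color $\alpha$. Their vertices are joined to every $v_s$ with $s\ne\alpha$.
\item Disjoint $t$-sets $Y_1,\dots,Y_t$ of color $\beta$. The vertices of $Y_i$ are joined to all of $X_i$ and to every $v_s$ with $s\notin\{\alpha,\beta\}$.
\item A $t$-set $Z$ of color $\gamma$. Its vertices are joined to every $v_s$ with $s\ne\gamma$.
\item For each $y\in Y_1\cup\dots\cup Y_t$ and $z\in Z$, a vertex $u_{yz}$ of color $\alpha$. It is joined to $y$, to $z$ and to every $v_s$ with $s\notin\{\alpha,\beta,\gamma\}$.
\end{enumerate}
Each new vertex has no earlier neighbor of its own color, and it has at least one and at most $d$ earlier neighbors of every other color. Thus the coloring is $d$-degenerate. It also follows by induction that every proper $r$-coloring of $F$ is obtained from this one by permuting the colors.

We begin with the lower bound. We extend $G_0$ to an $r$-partite graph $G$ by adding a part $C$ and $r-3$ further parts, each of size $n$. Every $c\in C$ receives a set $S(c)\subseteq W$ that contains each element with probability $1/L$, all choices being independent. We join $a\in A$ and $c\in C$ if $S(a)\cap S(c)=\emptyset$. Apart from the pairs $A,B$ and $A,C$, any two parts are completely joined.

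If $U\subseteq W$ and $|U|>\ell Lm$, then $S(c)$ is disjoint from $U$ with probability $(1-1/L)^{|U|}\le e^{-\ell m}\le 2^{-m}/n$. By Lemma \ref{sample}, the following holds with probability at least $1-2^{-qm}$.
\begin{itemize}
\item[(iii)] If $U\subseteq W$ is disjoint from $S(c)$ for $t$ distinct vertices $c\in C$, then $|U|\le \ell Lm$.
\end{itemize}

\begin{clm}\label{free}
If $G_0$ is spread and {\rm (iii)} holds, then $G$ is $F$-free.
\end{clm}

\begin{proof}[\bf Proof of Claim]
Consider a copy of $F$ in $G$. The parts of $G$ give a proper $r$-coloring of this copy. Hence there are distinct colors $\alpha,\beta,\gamma$ whose classes lie in $A$, $B$ and $C$, respectively. Take the vertices added for this triple, and let $U$ be the union of the sets $S(y)$ with $y\in Y_1\cup\dots\cup Y_t$.

For every such $y$ and every $z\in Z$ we have $S(y)\subseteq S(u_{yz})$ and $S(u_{yz})\cap S(z)=\emptyset$. Therefore, $U$ is disjoint from $S(z)$ for all $t$ vertices $z\in Z$, and $|U|\le \ell Lm$ by (iii). Since $X_i$ is completely joined to $Y_i$ for every $i$, this contradicts \eqref{spread}.
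\end{proof}

Pick one vertex from each part of $G$. These vertices form a clique with probability $M^{-m}(1-1/L)^{Lm}\ge(4M)^{-m}$, so the expected number of $r$-cliques is at least $n^r(4M)^{-m}$. By Lemma \ref{key}, the outcomes that violate an assumption of Claim \ref{free} contribute at most $3\cdot2^{-qm}n^r$ to this expectation. By \eqref{param}, some $F$-free outcome has at least
\[
\frac12\, n^r(4M)^{-m}\ge\frac1{8M}\,n^{r-\frac1{d+1}-\frac\eps2}
\]
copies of $K_r$. This graph has $rn$ vertices. Replacing $n$ by $\lfloor n/r\rfloor$ and adding isolated vertices, we obtain the lower bound for every sufficiently large $n$.

We turn to the upper bound. Let $h=|V(F^r)|$, $\lambda=h^2$ and $D=\lambda n^{1-1/(d+1)}$, and consider an $r$-graph on $n$ vertices with at least $2Dn^{r-1}$ hyperedges. We first pass to a full subhypergraph, as in \cite[Section 4.1]{MuVe}: as long as some $(r-1)$-set lies in at least one but fewer than $D$ hyperedges, we delete those hyperedges. We delete at most $Dn^{r-1}$ hyperedges in total. In the resulting $r$-graph $\cH$, every $(r-1)$-subset of a hyperedge lies in at least $D$ hyperedges, and the number $T$ of ordered hyperedges is at least $Dn^{r-1}$. Let $\partial\cH$ be the graph formed by the pairs that lie in a hyperedge of $\cH$.

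\begin{clm}\label{shadow}
The graph $\partial\cH$ contains $F$.
\end{clm}

\begin{proof}[\bf Proof of Claim]
We define a random homomorphism $\phi$ from $F$ to $\partial \cH$, and check that Lemma \ref{resample} applies with $\eta=1/\lambda$ at every resampling. Let $(\phi(v_1),\dots,\phi(v_r))$ be a uniformly random ordered hyperedge. We deal with the triples $(\alpha,\beta,\gamma)$ one by one. Write $a,b,c$ for the images of $v_\alpha,v_\beta,v_\gamma$, and $w$ for the tuple of the images of the other $r-3$ vertices $v_s$.

For each $x\in X_i$, we obtain $\phi(x)$ by resampling $a$ given $(b,c,w)$. This is a uniform choice among the at least $D$ vertices that extend $(b,c,w)$ to a hyperedge. The lemma applies, since $(a,b,c,w)$ takes each value with probability at most $1/T\le\lambda^{-1}n^{-(r-1)}$.

For each $y\in Y_i$, we obtain $\phi(y)$ by resampling $b$ given the $(r-1+d)$-tuple $R=(a,\phi(X_i),c,w)$. The lemma applies, since $(b,R)$ takes each value with probability at most
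\[
\frac1{TD^d}\le\frac1{D^{d+1}n^{r-1}}\le\lambda^{-1}n^{-(r-1+d)}.
\]
As $(\phi(y),R)$ is distributed as $(b,R)$, the tuple $(\phi(x),\phi(y),c,w)$ is a hyperedge for every $x\in X_i$. For the same reason, $(a,\phi(y),c,w)$ is a uniformly random ordered hyperedge.

For each $z\in Z$, we obtain $\phi(z)$ by resampling $c$ given $(a,b,w)$. Then $(a,b,\phi(z),w)$ is a hyperedge, and the lemma applies as it did for $X_i$.

Finally, we obtain $\phi(u_{yz})$ by resampling $a$ given the $(r-1)$-tuple $R'=(\phi(y),\phi(z),w)$. By the previous two paragraphs, $a$ is adjacent in $\partial\cH$ to every vertex of $R'$, hence so is $\phi(u_{yz})$. The tuple $(a,\phi(y),w)$ takes each value with probability at most $n/T$, and conditioned on all the earlier choices, $\phi(z)$ takes each value with probability at most $1/D$. Since $D^2\ge\lambda n$, it follows that $(a,R')$ takes each value with probability at most
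\[
\frac n{TD}\le\frac{n}{D^2n^{r-1}}\le\lambda^{-1}n^{-(r-1)},
\]
so the lemma applies again.

Thus $\phi$ is a homomorphism, and any two vertices of $F$ have the same image with probability at most $1/\lambda$. As $\binom h2<\lambda$, it is injective with positive probability.
\end{proof}

It remains to enlarge the edges of this copy of $F$. For each edge in turn, we take a hyperedge of $\cH$ containing it, and exchange the other $r-2$ vertices of this hyperedge one at a time for vertices not used so far. Each exchange is possible, since the $r-1$ vertices we keep lie in at least $D>h$ hyperedges. We obtain a copy of $F^r$, and therefore $\ex_r(n,F^r)\le 2\lambda n^{r-1/(d+1)}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main} for $r=2$]
Now $d\ge2$. Take $t$ vertex-disjoint copies of $K_{d,t}$, the $i$th with parts $X_i$ of size $d$ and $Y_i$ of size $t$. For all $i<j$, $y\in Y_i$ and $y'\in Y_j$, add a new vertex joined to $y$ and $y'$. We call these new vertices \textit{connectors}, and denote the resulting graph by $F'$. Let $F$ consist of two disjoint copies of $F'$ and a path with three edges and two new inner vertices, which joins a vertex of $Y_1$ in the first copy to a vertex of $Y_1$ in the second copy.

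The graph $F$ is connected and bipartite, and the sets $Y_i$ of the two copies lie in opposite color classes. To see that $F$ is $d$-degenerate, list first the sets $X_i$, then the sets $Y_i$, then the connectors and finally the inner vertices of the path.

\begin{clm}\label{free2}
If $G_0$ is spread, then it is $F$-free.
\end{clm}

\begin{proof}[\bf Proof of Claim]
In any copy of $F$ in $G_0$, one of the two copies of $F'$ has its sets $X_i$ in $A$ and its sets $Y_i$ in $B$. Any two vertices $y,y'\in Y_1\cup\dots\cup Y_t$ of this copy have a common neighbor $a\in A$, which is either a connector or a vertex of some $X_i$. Then $S(y)\cup S(y')$ is contained in $S(a)$, the graph of a function. Therefore, no two elements of the union in \eqref{spread} agree in their first two coordinates. This union has at most $Lm$ elements, a contradiction.
\end{proof}

The expected number of edges of $G_0$ is $n^2M^{-m}$. By Lemma \ref{key}, the outcomes that are not spread contribute at most $2\cdot2^{-qm}n^2$ to it. By \eqref{param}, there is an $F$-free graph with $2n$ vertices and at least $\frac1{8M}n^{2-1/(d+1)-\eps/2}$ edges. This implies the lower bound.

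For the upper bound we use a simple form of dependent random choice \cite{Fu,AKS}. Let $h=|V(F)|$, let $\lambda$ be a sufficiently large constant and let $D=\lambda n^{1-1/(d+1)}$. Consider a graph with $n$ vertices and at least $2Dn$ edges. After repeatedly deleting vertices of degree less than $D$, we are left with a graph $G$ of minimum degree at least $D$ that has at least $Dn$ edges.

A pair of vertices of $G$ is \textit{light} if it has fewer than $h$ common neighbors. Let $p(v)$ be the number of light pairs inside the neighborhood $N(v)$, so that $\sum_vp(v)\le hn^2/2$. We call $v$ \textit{good} if $p(v)\le\deg(v)^2/(32h)$. Every other vertex satisfies $\deg(v)\le 32hp(v)/D$. Hence the degrees of the vertices that are not good add up to at most $16h^2n^2/D<Dn$, and there is an edge $uv$ with both endpoints good. We reserve $u$ and $v$ as the inner vertices of the path.

We now choose $X_i$ and $Y_i\subseteq N(v)$ for $i=1,\dots,t$, so that no pair of vertices from different sets $Y_i$ is light. First we exclude from the sets $Y_i$ those vertices that lie in more than $\deg(v)/(4h)$ light pairs inside $N(v)$. As $v$ is good, there are at most $\deg(v)/4$ such vertices. In step $i$ we also exclude the vertices already used, and the at most $\deg(v)/4$ vertices of $N(v)$ that form a light pair with a vertex of $Y_1\cup\dots\cup Y_{i-1}$. At least $\deg(v)/2-h\ge D/4$ candidates remain in $N(v)$, and each of them has at least $D/2$ unused neighbors. The number of ways to pick a candidate and a $d$-set of its unused neighbors is at least
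\[
\frac D4\Big(\frac D{2d}\Big)^d=\frac{\lambda^{d+1}}{4(2d)^d}\,n^d>t\binom nd.
\]
Thus some $d$-set $X_i$ of unused vertices is completely joined to a $t$-set $Y_i$ of candidates, which completes step $i$.

We repeat the procedure in $N(u)$ for the second copy of $F'$, again avoiding the used vertices. The edge $uv$ then gives the required path. None of the pairs that need a connector is light, so the connectors can be picked greedily. We have found a copy of $F$, hence $\ex(n,F)\le2\lambda n^{2-1/(d+1)}$.
\end{proof}

\section{Concluding remarks}

The graph $F$ grows as $\eps$ decreases. For fixed $d$, our choice of parameters allows $\eps=O(\log\log t/\log t)$, and $F$ has $O(t^4)$ vertices for fixed $r$.

The graph in Corollary \ref{acyclic} is 2-degenerate and has $2|V(F)|-3$ edges. It is built from a triangle by repeatedly joining a new vertex to two old vertices of different colors. If the two old vertices are always required to be adjacent, then the same procedure gives graphs of treewidth two, whose 3-expansions have Tur\'an number $O(n^2)$ by \cite{KMV}. In $F$, only the vertices $u_{yz}$ violate this requirement. They also create a subdivision of a large complete bipartite graph, so $F$ is not planar. The planar case of the question, raised in \cite{KMV}, is not settled by our construction.

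For bipartite graphs $F$, it was shown in \cite{KMV} that $\ex_3(n,F^3)=O(n^2)$ whenever $\ex(n,F)=o(n^{\varphi})$, where $\varphi=(1+\sqrt5)/2$. The conjecture of Erd\H os would have made this criterion applicable to all 2-degenerate bipartite graphs, and an exponent slightly above $3/2$ would not have affected this. Since $5/3>\varphi$, Corollary \ref{degenerate} shows that the criterion does not cover this class. We do not know whether $\ex_3(n,F^3)=O(n^2)$ for every 2-degenerate bipartite graph $F$.

Finally, the upper bound in Theorem \ref{main} is proved only for the graphs constructed here. It is natural to ask whether $\ex_r(n,F^r)=O(n^{r-1/(d+1)})$ for every graph $F$ with a $d$-degenerate $r$-coloring. By Theorem \ref{main}, this exponent would be best possible for every $(r,d)\ne(2,1)$.

\end{document}
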